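\documentclass[twoside,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\hocolim}{hocolim}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sk}{sk}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tE}{\widetilde{E}}

\begin{document}

\title{Comparing localizations beyond algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55P60; Secondary 55R35, 55P45}
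\keywords{Localization, cellularization, monad, $\Gamma$-space, fundamental group}

\begin{abstract}
Casacuberta, Ravent\'os and Tonks proved that $L_fX\simeq L_{Tf}X$ if $T$ is the reduced monad of a simplicial operad and $X$ is a homotopy $T$-algebra. We extend this result and its cellular counterpart to all coaugmented functors $T$ defined by $\Gamma$-spaces and all connected spaces $X$ for which $X\to TX$ has a homotopy retraction, and we prove a partial converse. We then show that high connectivity is no substitute for a retraction, even on fundamental groups: for every $n$, every finite perfect group is the fundamental group of a localization of an $n$-connected space. This gives a negative answer to the long-standing question of whether $f$-localizations preserve simply connected spaces.
\end{abstract}

\maketitle

\section{Introduction}

Localizations and cellularizations of spaces respect many kinds of multiplicative structure. This was established by Bousfield and Farjoun for loop spaces and for products of abelian Eilenberg--Mac\,Lane spaces, or GEMs \cite{Bo,DF}. It was later studied for algebraic theories \cite{Ba} and for algebras over monads \cite{BW,CRT,WY}. Casacuberta, Ravent\'os and Tonks proved in \cite[Corollary~10.3 and Theorem~10.7]{CRT} that, if $T$ is the reduced monad of a simplicial operad and $X$ is a $T$-algebra up to homotopy, then
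\begin{equation}
\label{main}
L_fX\simeq L_{Tf}X \qquad\text{and}\qquad C_AX\simeq C_{TA}X.
\end{equation}
Here $L_f$ is localization with respect to a map $f$ and $C_A$ is cellularization with respect to a space~$A$. For $T=SP^\infty$ the first formula goes back to~\cite{CRTai}.

In this article we ask how far \eqref{main} extends. An $n$-connected space is an infinite loop space in a range of dimensions that grows with~$n$. One might therefore expect the first formula to hold, at least in low degrees, for $T=\Omega\Sigma$ and every highly connected space~$X$. This leads to another comparison map considered in \cite{CGT,CRT}, namely
\begin{equation}
\label{alpha}
\alpha\colon \pi L_fX\longrightarrow L_{\pi f}(\pi X),
\end{equation}
where $\pi$ denotes the fundamental groupoid. For a simply connected space $X$, this map is an equivalence if and only if $L_fX$ is simply connected. Whether that is always so is a question usually attributed to Farjoun, and it is recorded as a long-standing open problem in \cite[Example~6.2]{CRT}. Connectivity of localizations was studied in~\cite{Tai}, and simple connectivity of localized spheres is a hypothesis in the main theorems of~\cite{St}. We settle the question in the negative.

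Our results are the following.

\subsection{Retracts instead of algebras}

Theorem~\ref{retracts} shows that no multiplication on $T$ is needed in~\eqref{main}. It is enough that $T$ be the functor defined by a $\Gamma$-space with a chosen unit, and that $X$ be a connected space for which the unit $X\to TX$ has a homotopy retraction. This includes the monads of all pointed simplicial algebraic theories, as well as functors that are not monads, such as finite symmetric products. For monads of operads, the passage from algebras to their retracts can also be deduced from \cite{CRT} by naturality.

\subsection{Necessary conditions}

Conversely, if such a functor $T$ is a monad and the natural map $L_{Tf}X\to L_fX$ is an equivalence for all~$f$, then $\pi_*X\to\pi_*TX$ is a pure monomorphism (Theorem~\ref{converse}). It follows that the retraction hypothesis is optimal in two basic cases. For $T=SP^\infty$ and spaces with finitely generated homology groups, the comparison holds for all $f$ precisely on GEMs. For $T=\Omega\Sigma$ and spheres, it holds precisely on $S^1$, $S^3$ and~$S^7$.

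\subsection{Localizations of simply connected spaces}

Our principal result is Theorem~\ref{counterexample}. \emph{For every finite perfect group $G$ and every $n\ge 2$ there is an $n$-connected space $X$, with finitely many cells in each dimension, and a map $f$ such that}
\begin{equation}
\label{pione}
\pi_1(L_fX)\cong G.
\end{equation}
Thus localizations do not preserve simple connectivity, and universal covers of local spaces need not be local. In these examples $L_{\Omega\Sigma f}X$ is simply connected, so there is no range of positive degrees in which \eqref{main} holds for all highly connected spaces. Finiteness of $G$ cannot be omitted: some infinite perfect groups do not occur in~\eqref{pione}, by Proposition~\ref{infinite}.

\subsection{Methods and remaining questions}

We construct a map $X\to Y$ along which every map $X\to Y$ extends uniquely, by arranging that each such map is either trivial or rigid on a certain subspace of~$X$. Dichotomies of this kind are familiar from localizations of groups; see~\cite{BaF} and the recent non-nilpotent localization of a finite $p$-group found by Ivanov and Kadantsev~\cite{IK}. Examples of groups yield aspherical spaces and therefore do not bear on~\eqref{pione}. We get past this by means of $2$-completion. Thanks to the Sullivan conjecture \cite{Mi,La}, in the form given to it by Broto, Levi and Oliver~\cite{BLO2}, a finite $2$-group remains visible in a completed space after it has been removed from the fundamental group.

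The spaces $X$ in \eqref{pione} are infinite-dimensional, and we do not decide whether a localization of a simply connected finite complex is simply connected. We do not treat non-perfect groups, and we do not know whether the retraction hypothesis in Theorem~\ref{retracts} is necessary for every monad~$T$.

\section{Localizations, cellularizations and $\Gamma$-spaces}

Spaces are simplicial sets, and equivalences are weak equivalences. We write $\map$ and $\map_*$ for the derived unbased and based function complexes. We write $[-,-]$ for free homotopy classes and $\map(-,-)_0$ for the component of the constant maps into a connected space.

A space $Z$ is \emph{$f$-local} if $\map(f,Z)$ is an equivalence. If $f$ is a based map and $Z$ is connected, then $\map_*(f,Z)$ may be used instead. A map $g$ is an \emph{$f$-equivalence} if every $f$-local space is $g$-local. The localization $l\colon X\to L_fX$ is an $f$-equivalence into an $f$-local space, which is connected if $X$ is. Dually, a based map $g$ is an \emph{$A$-equivalence} if $\map_*(A,g)$ is an equivalence, a space $B$ is \emph{$A$-cellular} if all $A$-equivalences are $B$-equivalences, and $C_AX\to X$ is an $A$-equivalence from an $A$-cellular space. The based $f$-equivalences and the $A$-cellular spaces are both closed under pointed homotopy colimits, finite products, and smashing with a fixed pointed space. See \cite[Chapters 1 and~2]{DF}.

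A \emph{$\Gamma$-space} is a functor $\Phi$ from finite pointed sets to pointed spaces with $\Phi(*)=*$. It extends to all pointed sets by filtered colimits. Its \emph{prolongation} $T$ sends a pointed space $X$ to the diagonal of $[k]\mapsto\Phi(X_k)$. This is a simplicial functor that preserves equivalences \cite[\S\,4]{BF}, and each vertex of $\Phi(S^0)$ defines a simplicial natural transformation $\eta\colon\mathrm{Id}\to T$.

\begin{defi}
A pair $(T,\eta)$ obtained in this way is a \emph{coaugmented $\Gamma$-functor}. A pointed space $X$ is a \emph{$T$-retract} if $\eta_X$ has a left inverse in the pointed homotopy category.
\end{defi}

The reduced monad of a simplicial operad is defined degreewise, preserves filtered colimits and sends $*$ to~$*$. Hence it is a coaugmented $\Gamma$-functor, and its homotopy algebras are $T$-retracts. The next lemma extends \cite[Lemmas 9.1 and~9.2]{CRT} by a standard resolution argument; compare with~\cite{Ba}.

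\begin{lemma}
\label{gamma}
The prolongation $T$ of any $\Gamma$-space preserves $f$-equivalences for every $f$ and $A$-cellular spaces for every~$A$.
\end{lemma}

\begin{proof}
Let $\Gamma(m,m')$ be the pointed set of based maps $m_+\to m'_+$, where $m_+=\{0,\dots,m\}$. Consider the bar construction
\[
B_k(X)=\bigvee_{m_0,\dots,m_k}X^{m_0}\wedge\Gamma(m_1,m_0)\wedge\cdots\wedge\Gamma(m_k,m_{k-1})\wedge\Phi((m_k)_+).
\]
The augmentation $|B_\bullet(X)|\to TX$ is an equivalence if $X$ is a finite pointed set, since there is then an extra degeneracy. It is therefore an equivalence for all pointed sets, by passing to filtered colimits, and for all pointed spaces, by passing to diagonals. Each $B_k$ is a wedge of functors of the form $X\mapsto X^m\wedge K$, so the closure properties above apply.
\end{proof}

\section{Comparison maps on retracts}

Let $(T,\eta)$ be a coaugmented $\Gamma$-functor. By Lemma~\ref{gamma}, $Tf$ is an $f$-equivalence for every based map~$f$, and $TA$ is $A$-cellular for every~$A$. Hence there are comparison maps
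\[
\gamma\colon L_{Tf}X\longrightarrow L_fX \qquad\text{and}\qquad \delta\colon C_{TA}X\longrightarrow C_AX,
\]
respectively under and over~$X$. The retraction of function complexes used in the next proof comes from \cite[Lemma~10.1]{CRT}.

\begin{theorem}
\label{retracts}
Let $(T,\eta)$ be a coaugmented $\Gamma$-functor and $X$ a connected $T$-retract.
\begin{itemize}
\item[{\rm (a)}] $\gamma\colon L_{Tf}X\to L_fX$ is an equivalence for every based map~$f$.
\item[{\rm (b)}] $\delta\colon C_{TA}X\to C_AX$ is an equivalence for every pointed space~$A$.
\end{itemize}
Moreover, $L_fX$ and $C_AX$ are $T$-retracts.
\end{theorem}

\begin{proof}
If $Z$ is a Kan complex and $s\colon TZ\to Z$ satisfies $s\circ\eta_Z\simeq\id$, then there are maps, natural in~$V$,
\begin{equation}
\label{retraction}
\map_*(V,Z)\longrightarrow\map_*(TV,Z)\longrightarrow\map_*(V,Z),
\end{equation}
given by $g\mapsto s\circ Tg$ and by restriction along~$\eta_V$. Their composite is induced by $s\circ\eta_Z$, so it is an equivalence. We may assume that $X$ is a Kan complex and choose $r\colon TX\to X$ with $r\circ\eta_X\simeq\id$.

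For (a), let $l\colon X\to Z=L_{Tf}X$. By Lemma~\ref{gamma}, $Tl$ is a $Tf$-equivalence, so there is a map $s\colon TZ\to Z$ with $s\circ Tl\simeq l\circ r$. Then $s\circ\eta_Z\circ l\simeq l$, whence $s\circ\eta_Z\simeq\id$. By~\eqref{retraction}, $\map_*(f,Z)$ is a homotopy retract of the equivalence $\map_*(Tf,Z)$. Thus the connected space $Z$ is $f$-local. Since every $Tf$-equivalence is an $f$-equivalence, $l$ is an $f$-localization.

For (b), choose $c\colon Z=C_{TA}X\to X$ to be a fibration. Since $TZ$ is $TA$-cellular, $\map_*(TZ,c)$ is a trivial fibration, and there is a map $s\colon TZ\to Z$ with $c\circ s=r\circ Tc$. Then $c\circ s\circ\eta_Z\simeq c$, whence $s\circ\eta_Z\simeq\id$. The maps \eqref{retraction} for $(Z,s)$ and for $(X,r)$ commute with~$c$. Hence $\map_*(A,c)$ is a homotopy retract of $\map_*(TA,c)$, and $c$ is an $A$-equivalence. Finally, $Z$ is $A$-cellular because $TA$ is.
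\end{proof}

\begin{ex}
\label{Hspaces}
Let $J$ be the James construction, which is equivalent to $\Omega\Sigma$ on connected spaces, and let $J_k$ be its $k$th stage. For $2\le k\le\infty$, the connected $J_k$-retracts are the connected $H$-spaces~\cite{Ja}. Hence
\[
L_fX\simeq L_{J_kf}X \qquad\text{and}\qquad C_AX\simeq C_{J_kA}X
\]
for every connected $H$-space~$X$, homotopy associative or not. The theorem also applies to the finite symmetric products~$SP^k$. Since connective spectra are modelled by $\Gamma$-spaces~\cite{BF}, it applies as well to $\Omega^\infty(E\wedge\Sigma^\infty-)$ for any connective spectrum $E$ with a chosen element of~$\pi_0E$, without a ring structure.
\end{ex}

If $\pi$ is a group and $m\ge 0$, we denote by $\pi/m$ its quotient by the subgroup generated by all $m$th powers. Thus $\pi/0=\pi$.

\begin{theorem}
\label{converse}
Let $(T,\eta)$ be a coaugmented $\Gamma$-functor that underlies a monad. Let $X$ be a pointed connected space such that $\gamma\colon L_{Tf}X\to L_fX$ is an equivalence for all maps $f$ of pointed connected spaces. Then
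\[
\eta_*\colon\pi_N(X)/m\longrightarrow\pi_N(TX)/m
\]
is injective for all $N\ge 1$ and $m\ge 0$.
\end{theorem}

\begin{proof}
Let $g$ be the wedge of $S^{N+1}\to *$ and $S^N\to S^N\cup_me^{N+1}$. A connected space is $g$-local if and only if it is an $N$-type whose $N$th homotopy group is annihilated by~$m$. For a connected space~$K$, one obtains $L_gK$ by attaching $(N+1)$-cells along $m$th powers and taking the $N$th Postnikov section. Hence $\pi_N(L_gK)=\pi_N(K)/m$.

Let $l\colon TX\to Z=L_gTX$, and suppose that $x\in\pi_N(X)$ has trivial image in $\pi_N(Z)$. Assume that $X$ is a Kan complex and let $f\colon X\to X'$ be obtained by attaching an $(N+1)$-simplex along~$x$. We claim that $Tf$ is a $g$-equivalence.

The map $l\circ\eta_X$ extends to a map $e\colon X'\to Z$. Since $Tl$ is a $g$-equivalence, there is a map $a\colon TZ\to Z$ with $a\circ Tl\simeq l\circ\mu_X$, where $\mu$ is the multiplication of~$T$. Then
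\[
a\circ Te\circ Tf=a\circ Tl\circ T\eta_X\simeq l.
\]
Hence $\map(Tf,K)$ is surjective on components for every $g$-local space~$K$. On the other hand, $f$ is bijective in simplicial degrees $\le N$, and so is~$Tf$. Thus $Tf$ is $N$-connected. As $K$ is an $N$-type, the homotopy fibres of $\map(Tf,K)$ are empty or contractible. This proves the claim.

It follows that $X\to L_gX$ factors through $L_{Tf}X\simeq L_fX$. Since $x$ becomes trivial in $L_fX$, it is trivial in $\pi_N(X)/m$.
\end{proof}

\begin{corollary}
\label{sharp}
Let $f$ range over all maps of pointed connected spaces.
\begin{itemize}
\item[{\rm (a)}] If $X$ is connected and its homology groups are finitely generated, then $L_{SP^\infty f}X\to L_fX$ is an equivalence for all $f$ if and only if $X$ is a GEM.
\item[{\rm (b)}] For $n\ge1$, the map $L_{\Omega\Sigma f}S^n\to L_fS^n$ is an equivalence for all $f$ if and only if $n=1$, $3$ or~$7$.
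\end{itemize}
\end{corollary}

\begin{proof}
Sufficiency follows from Theorem~\ref{retracts}. For necessity in~(a), Theorem~\ref{converse} says that each Hurewicz map $\pi_N(X)\to H_N(X)$ is injective with pure image. A pure subgroup of a finitely generated abelian group is a direct summand. Retractions $H_N(X)\to\pi_N(X)$ then yield an equivalence $X\to\prod_NK(\pi_N(X),N)$.

In (b), the Whitehead square of the identity of $S^n$ vanishes in $\Omega\Sigma S^n$, hence also in $S^n$ by Theorem~\ref{converse}. So $S^n$ is an $H$-space, and Adams' theorem~\cite{Ad} applies.
\end{proof}

\begin{obs}
With our unbased definition of local spaces, connectedness is needed in part~(a) of Theorem~\ref{retracts} even for strict algebras. Indeed, adjoining a disjoint unit to $S^2$ with the constant multiplication gives a monoid, for which the conclusion fails by Corollary~\ref{sharp}. If based function complexes are used and $f$ is a map of connected spaces, then $L_f$ and $L_{Tf}$ only affect the basepoint component, so there is no loss in assuming that $X$ is connected.
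\end{obs}

\section{Rigid extensions of perfect groups}

We now turn to the proof of~\eqref{pione}. Fix a nontrivial finite perfect group~$G$. A \emph{$2$-element} is an element whose order is a power of~$2$. Since groups of odd order are solvable~\cite{FT}, $G$ has no nontrivial quotient of odd order, and so it is generated by its $2$-elements.

\begin{proposition}
\label{groups}
There is a finite group $R$ with normal subgroups $U\subseteq Q$ such that $R/Q\cong G$ and the following hold:
\begin{itemize}
\item[{\rm (i)}] Every $2$-element of $R$ of order at most $|G|$ belongs to~$Q$.
\item[{\rm (ii)}] No odd prime divides both $|Q|$ and~$|G|$.
\item[{\rm (iii)}] $U$ is an elementary abelian $2$-group of rank at least~$3$. It is its own centralizer in~$R$, and it is the only subgroup of $R$ isomorphic to~$U$.
\item[{\rm (iv)}] Let $\rho\colon Q\to R$ be a homomorphism that is injective on $U$ and sends $R$-conjugate elements of $U$ to $R$-conjugate elements. Then $\rho$ extends to exactly one endomorphism of~$R$.
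\end{itemize}
\end{proposition}

\begin{proof}
Choose $m$ with $2^m\ge|G|$. For each involution $t\in G$, let $M_t$ be the $G$-module coinduced from the trivial $\langle t\rangle$-module $\ZZ/2^m$. Under Shapiro's isomorphism
\[
H^2(G;M_t)\cong H^2(\langle t\rangle;\ZZ/2^m),
\]
pick the class corresponding to the extension $\ZZ/2^{m+1}$ of~$\langle t\rangle$. These classes define an extension $R_0$ of $G$ with kernel $Q_0=\prod_tM_t$. Shapiro's isomorphism is restriction followed by evaluation $M_t\to\ZZ/2^m$, so the preimage of $\langle t\rangle$ in $R_0$ maps to $\ZZ/2^{m+1}$ over~$\langle t\rangle$. Every lift of $t$ is sent to a generator and therefore has order greater than~$|G|$.

Let $q$ be an odd prime not dividing $|G|$, and let $\FF$ be a finite field of characteristic~$2$ whose group of units has a subgroup $W$ of order~$q$. The group $\Lambda=W\times R_0$ acts faithfully on the group algebra $M=\FF[R_0]$ by scalars and left translations. Put $k=\dim_{\FF_2}M$ and
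\[
U=M^k,\qquad R=U\rtimes\Lambda,\qquad Q=U\rtimes(W\times Q_0).
\]
Part (ii) is clear. A $2$-element outside $Q$ has a power that maps to an involution of~$G$, which gives~(i).

The group $U$ has rank $k^2\ge3$, and it is its own centralizer because $\Lambda$ acts faithfully. Let $U'$ be an elementary abelian $2$-subgroup of $R$ not contained in~$U$. Its image in $\Lambda$ lies in $R_0$ and contains some $\lambda\ne1$. Then $U'\cap U$ is contained in the fixed subgroup $(M^\lambda)^k$, which has index at least $2^k$ in~$U$. Since $2^k>|R_0|$, we get $|U'|\le 2^{-k}|U||R_0|<|U|$. This proves~(iii).

For (iv), view $\Lambda$ as a subgroup of $\Aut(U)$. We first show that an automorphism $\beta$ of $U$ preserving each $\Lambda$-orbit belongs to~$\Lambda$. Such a $\beta$ preserves the $k$ summands of $M^k$ and the diagonal, so $\beta=\beta_0\times\cdots\times\beta_0$ for some automorphism $\beta_0$ of~$M$. Let $u\in M^k$ be an element whose entries form an $\FF_2$-basis of~$M$. Then $\beta(u)=\lambda u$ for some $\lambda\in\Lambda$, and hence $\beta=\lambda$.

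Now let $\rho$ be as in~(iv). By (iii), it restricts to an automorphism $\sigma$ of~$U$. This automorphism sends each $\Lambda$-orbit into an orbit, and so it permutes the orbits, as $U$ is finite. By the previous paragraph, $\sigma$ normalizes~$\Lambda$. Hence $(u,\lambda)\mapsto(\sigma u,\sigma\lambda\sigma^{-1})$ is an automorphism of~$R$. After composing with its inverse, we may assume that $\rho$ is the identity on~$U$.

Let $\Lambda'$ be either $W\times Q_0$ or~$\Lambda$. By faithfulness, a homomorphism $U\rtimes\Lambda'\to R$ that is the identity on $U$ sends each $\lambda\in\Lambda'$ to $d(\lambda)\lambda$, for a crossed homomorphism $d\colon\Lambda'\to U$. Since $W$ is a normal subgroup of odd order with $U^W=0$, we have $H^0(\Lambda';U)=H^1(\Lambda';U)=0$. So the homomorphism is conjugation by a unique element of~$U$. Applying this to both choices of $\Lambda'$ proves~(iv).
\end{proof}

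\section{Maps into completed graphs of groups}
\label{graphs}

We write $K^\wedge$ for the Bousfield--Kan $\FF_2$-completion of a space~$K$. Completed spaces are local with respect to mod~$2$ homology equivalences. If the components of $K$ have finite fundamental groups, then $K\to K^\wedge$ is a mod~$2$ homology equivalence and $K^\wedge$ is $2$-complete \cite[VII.5.1]{BK}.

Let $P$ be a finite $2$-group. We use the following three known results.
\begin{itemize}
\item[(A)] If $K$ is a finite complex, then $K\to\map(BP,K)$ and $K^\wedge\to\map(BP,K^\wedge)$ are equivalences. This is the Sullivan conjecture \cite{Mi,Ca,La}.
\item[(B)] If $H$ is a finite group, then $\map(BP,BH)^\wedge\simeq\map(BP,BH^\wedge)$; see \cite{DZ} and \cite[Proposition~2.1]{BLO1}. Here $\map(BP,BH)\simeq\coprod_\rho BC_H(\rho(P))$, with $\rho$ running over the conjugacy classes of homomorphisms $P\to H$.
\item[(C)] Let $F$ be a diagram of spaces indexed by a finite category with finite-dimensional nerve. Suppose that $\map(BP',F(c))$ is $2$-complete, with finite mod~$2$ cohomology in each degree, for all objects $c$ and all subgroups $P'\subseteq P$. Then the natural map
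\[
\big(\hocolim\map(BP,F)\big)^\wedge\longrightarrow\map\big(BP,(\hocolim F)^\wedge\big)
\]
is an equivalence. This is a special case of \cite[Proposition~4.2]{BLO2}, where the finite indexing category is only required to have bounded higher limits.
\end{itemize}

\begin{lemma}
\label{hocolim}
The conclusion of {\rm (C)} also holds if each value of $F$ is a finite disjoint union of classifying spaces of finite groups and of connected finite complexes with finite fundamental groups.
\end{lemma}

\begin{proof}
By (A) and (B), the diagram $F^\wedge$ satisfies the hypotheses of~(C). Moreover, $F\to F^\wedge$ and $\map(BP,F)\to\map(BP,F^\wedge)$ are objectwise mod~$2$ homology equivalences, so they induce equivalences of completed homotopy colimits.
\end{proof}

With $U\subseteq Q\subseteq R$ as in Proposition~\ref{groups}, we define a finite connected graph of groups as follows.
\begin{itemize}
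\item There is a central vertex $v_0$ with group~$Q$.
\item For each pair $(u,u')$ of $R$-conjugate nontrivial elements of $U$ there is a loop at~$v_0$. Its group has order $2$ and identifies $u$ with~$u'$.
\item For each nontrivial $u\in U$ and each nontrivial $2$-element $y\in Q$ there is a vertex with the dihedral $2$-group
\[
D_{u,y}=\langle a,b\mid a^2=b^2=(ab)^{|y|}=1\rangle,
\]
where $|y|$ is the order of~$y$. It is joined to $v_0$ by three edges with cyclic groups, which identify $a$ with~$u$, $b$ with~$u$, and $ab$ with~$y$.
\end{itemize}
Let $I$ be the category whose objects are the vertices and the edges, with two arrows from each edge to its ends. Let $H_c$ be the group at the object~$c$. Fix $n\ge2$, and let $X$ be the mapping cone of the inclusion
\[
\hocolim_{c\in I}\sk_nBH_c\longrightarrow\hocolim_{c\in I}BH_c.
\]
All the relative cells have dimension greater than~$n$, so $X$ is $n$-connected. It has finitely many cells in each dimension, and it contains~$BQ$. Put
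\begin{equation}
\label{pushout}
E=X\cup_{BQ}BR.
\end{equation}
Then $\pi_1E\cong R/Q\cong G$ by van Kampen's theorem. Let $\tE$ be the universal cover of~$E$, and define
\[
\tY=\tE^\wedge \qquad\text{and}\qquad Y=\tY_{hG},
\]
where the subscript denotes homotopy orbits. The space $\tY$ is simply connected and $2$-complete, and it is equivalent to the universal cover of~$Y$. The map $E\simeq\tE_{hG}\to Y$ induces an isomorphism of fundamental groups.

We will often use the following elementary fact. If $K$ is connected and $Z$ is a $G$-space, then $\map(K,Z)_{hG}$ is the union of those components of $\map(K,Z_{hG})$ that consist of maps lifting to~$Z$.

\begin{lemma}
\label{maps}
Let $P$ be a finite $2$-group.
\begin{itemize}
\item[{\rm (a)}] Every map $BP\to Y$ that is nontrivial on $\pi_1$ factors up to homotopy through~$BR$.
\item[{\rm (b)}] The inclusion of constant maps $\tY\to\map(BP,\tY)_0$ is an equivalence.
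\item[{\rm (c)}] Every class in $[BP,\tY]$ is represented by a homomorphism $\rho\colon P\to H$, where $H$ is $Q$ or a dihedral vertex group at one of its lifts to~$\tE$. The kernel of $\rho$ depends only on the class, and the class is null if and only if $\rho$ is trivial.
\item[{\rm (d)}] If $\rho(P)$ is not cyclic, then the only representatives of its class are the $H$-conjugates of~$\rho$, and the corresponding component of $\map(BP,\tY)$ is $BC_H(\rho(P))^\wedge$.
\item[{\rm (e)}] Two involutions of $Q$ defining the same class in $[B\ZZ/2,\tY]$ are conjugate in~$R$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $I^+$ be obtained from $I\times\{0\to1\}$ by adding an object $\infty$ and a unique arrow $(c,0)\to\infty$ for each~$c$. This is a finite category with two-dimensional nerve. The space $X$ is the homotopy colimit of the diagram on $I^+$ with values $\sk_nBH_c$ at $(c,0)$, $BH_c$ at $(c,1)$, and a point at~$\infty$. No arrow other than the identity leaves $(v_0,1)$, so replacing the value there by $BR$ gives a diagram with homotopy colimit~$E$. For a subgroup $S\subseteq G$, the cover $\tE/S$ is the homotopy colimit of the induced covers of the values. Lemma~\ref{hocolim} applies to this diagram.

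If $S$ is a $2$-group, then it acts nilpotently on the mod~$2$ homology of~$\tE$, so $(\tE/S)^\wedge\simeq\tY_{hS}$ by \cite[II.5.1]{BK}. Every map $BP\to Y$ lifts to $\tY_{hS}$ for some $2$-subgroup~$S$. By Lemma~\ref{hocolim}, it factors up to homotopy through one of the values of the diagram. Only $BR$ maps nontrivially to~$\pi_1Y$, which proves~(a).

Now take $S=1$. The graph of groups lifts to a graph of groups in~$\tE$, with a single central vertex with group $Q$ and with $|G|$ copies of each edge and of each other vertex. The homomorphisms from the lifted edge groups into $Q$ are $R$-conjugates of the original ones.

By Lemma~\ref{hocolim}, $\map(BP,\tY)$ is the completion of a homotopy colimit of function complexes, which we next describe. Since all edge homomorphisms are injective, it is a disjoint union of two parts. The first part comes from the trivial homomorphisms and the finite complexes, and by (A) it is~$\tE$. The second part is a graph of spaces. It has a vertex, or an edge, with space $BC_H(\rho(P))$ for each conjugacy class of nontrivial homomorphisms $\rho$ from $P$ to a vertex group, or an edge group,~$H$. Kernels are constant on the components of this graph. This proves (b) and~(c).

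As the edge groups are cyclic, a homomorphism with non-cyclic image is an isolated vertex of this graph, which gives~(d).

Finally, let $P=\ZZ/2$. The group $D_{u,y}$ has exactly three conjugacy classes of involutions, represented by $a$, $b$ and $(ab)^{|y|/2}$. Each class meets the group of exactly one adjacent edge. Hence all vertices of the graph of spaces that come from dihedral groups have valence one. Two classes of involutions of $Q$ in the same component are thus joined by a path of lifted loops, and these only join $R$-conjugate elements. This proves~(e).
\end{proof}

By part (c), we may speak of the \emph{kernel} of a map $BP\to\tY$. It consists of the elements $x$ such that the restriction of the map to $B\langle x\rangle$ is null. The next lemma is essentially due to Dwyer~\cite{Dw}; we include a proof.

\begin{lemma}
\label{sylow}
Let $H$ be a finite group with Sylow $2$-subgroup~$S$. A map $BH\to\tY$ that is null on $BS$ is null. The inclusions $\tY\to\map(BH,\tY)_0$ and $Y\to\map(BH,Y)_0$ are equivalences.
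\end{lemma}

\begin{proof}
Let $N$ be the simplicial $H$-set with $N_k=(H/S)^{k+1}$. It contracts $S$-equivariantly to the trivial coset. Hence $N_{hH}\simeq BH$ and $N/S$ is contractible. Since the index of $S$ is odd, the transfer shows that $N/H$ is mod~$2$ acyclic.

The space $\map(BH,\tY)$ is the homotopy limit of the cosimplicial space
\[
[k]\longmapsto\prod_{x\in N_k/H}\map(BH_x,\tY),
\]
where the stabilizers $H_x$ are conjugate to subgroups of~$S$. The maps that are null on $BS$ form the homotopy limit of the null components. By part~(b) of Lemma~\ref{maps}, this is $\map(N/H,\tY)$, which is equivalent to $\tY$ because $\tY$ is $2$-complete. This proves the claims about~$\tY$. The claim about $Y$ follows by taking homotopy orbits.
\end{proof}

For $U\subseteq H\subseteq R$, let $\map(BH,BR)_{\rm inj}$ be the union of the components of those homomorphisms that are injective on~$U$. Let $\map(BH,Y)_{\rm inj}$ be the union of the components of those maps whose restriction to $BU$ lifts to a map $BU\to\tY$ with trivial kernel.

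\begin{lemma}
\label{rigid}
For $U\subseteq H\subseteq R$, composition with $BR\to Y$ is an equivalence
\[
\map(BH,BR)_{\rm inj}\longrightarrow\map(BH,Y)_{\rm inj}.
\]
\end{lemma}

\begin{proof}
We use part (iii) of Proposition~\ref{groups}. The group $U$ does not embed in a dihedral group, and every embedding of $U$ in $R$ has image~$U$, with centralizer~$U$. Since $BU$ is $2$-complete, parts (c) and (d) of Lemma~\ref{maps} show that
\[
\map(BU,BQ)\longrightarrow\map(BU,\tY)
\]
restricts to an equivalence between the subspaces of maps with trivial kernel. This map is $G$-equivariant if $BQ$ is modelled by the corresponding cover of~$BR$. Taking homotopy orbits proves the case $H=U$.

In general, $\map(BH,Z)\simeq\map(EH/U,Z)^{h(H/U)}$ naturally in~$Z$, where $EH/U\simeq BU$. The subspaces $\map(EH/U,-)_{\rm inj}$ are invariant under $H/U$, and their homotopy fixed points are the subspaces $\map(BH,-)_{\rm inj}$. So the general case follows.
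\end{proof}

\section{Localizations of simply connected spaces}

We keep the notation of Section~\ref{graphs}. Although $Y$ has fundamental group~$G$, it receives no essential maps from~$BG$.

\begin{proposition}
\label{null}
The inclusion of constant maps $Y\to\map(BG,Y)$ is an equivalence.
\end{proposition}

\begin{proof}
By Lemma~\ref{sylow}, it is enough to prove that every map $\varphi\colon BG\to Y$ lifts to a map into $\tY$ that is null on $BS$, where $S$ is a Sylow $2$-subgroup of~$G$.

Let $x\in G$ be a $2$-element. If $\varphi_*(x)\ne1$, then part~(a) of Lemma~\ref{maps} yields a homomorphism $\langle x\rangle\to R$ whose image is not contained in~$Q$. This contradicts part~(i) of Proposition~\ref{groups}. Since $G$ is generated by $2$-elements, $\varphi$ is trivial on $\pi_1$ and lifts to a map $\widetilde\varphi\colon BG\to\tY$.

Represent the restriction of $\widetilde\varphi$ to $BS$ by a homomorphism $\rho\colon S\to H$ as in Lemma~\ref{maps}. Let $P\subseteq S$ be a subgroup, let $g\in N_G(P)$ have odd order, and let $c_g$ denote conjugation by $g$ on~$P$. Inner automorphisms of $G$ induce self-maps of $BG$ that are freely homotopic to the identity. Hence $\rho|_P$ and $\rho|_P\circ c_g$ represent the same class in $[BP,\tY]$. In particular they have the same kernel, so $c_g$ induces an automorphism $\theta$ of $\rho(P)$, whose order is an odd divisor of~$|G|$.

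If $\rho(P)$ is cyclic, then its automorphism group is a $2$-group, so $\theta=\id$. Otherwise, $\theta$ is conjugation by an element of~$H$, by part~(d) of Lemma~\ref{maps}. Since $H$ is either $Q$ or a $2$-group, part~(ii) of Proposition~\ref{groups} again gives $\theta=\id$.

Thus $\rho$ is trivial on all elements $x^{-1}gxg^{-1}$ with $x\in P\subseteq S$ and $g\in N_G(P)$ of odd order. Puig's hyperfocal subgroup theorem \cite[\S\,1.1]{Pu} states that these elements generate $S\cap O^2(G)$, where $O^2(G)$ is the smallest normal subgroup of $G$ whose index is a power of~$2$. As $G$ is perfect, $O^2(G)=G$. Hence $\rho$ is trivial.
\end{proof}

\begin{proposition}
\label{dichotomy}
For every map $\varphi\colon X\to Y$, the restriction of $\varphi$ to $BQ$ is either null or induced by a homomorphism $\rho\colon Q\to R$ satisfying the hypotheses of part~{\rm (iv)} of Proposition~{\rm \ref{groups}}.
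\end{proposition}

\begin{proof}
As $X$ is simply connected, $\varphi$ lifts to a map $\widetilde\varphi\colon X\to\tY$. Say that a $2$-element $x$ of a vertex group is \emph{killed} if $\widetilde\varphi$ is null on $B\langle x\rangle$. The killed elements of each $2$-subgroup form a subgroup, by part~(c) of Lemma~\ref{maps}. If two elements are identified by an edge and one of them is killed, then so is the other.

Suppose first that some nontrivial $u\in U$ is killed, and let $y$ be any nontrivial $2$-element of~$Q$. The generators $a$ and $b$ of $D_{u,y}$ are killed, hence so is $ab$, and hence so is~$y$. Therefore $\widetilde\varphi$ is null on the classifying space of a Sylow $2$-subgroup of~$Q$. By Lemma~\ref{sylow}, it is null on~$BQ$.

Otherwise, the restriction of $\widetilde\varphi$ to $BU$ has trivial kernel. By Lemma~\ref{rigid}, the restriction of $\varphi$ to $BQ$ is then induced by a homomorphism $\rho\colon Q\to R$ that is injective on~$U$. The lifts to $\tY$ of $\varphi|_{BU}$ are represented by the $R$-conjugates of~$\rho|_U$. So, after conjugating~$\rho$, we may assume that $\rho|_U$ represents $\widetilde\varphi|_{BU}$. If $u$ and $u'$ are $R$-conjugate nontrivial elements of~$U$, then the corresponding loop provides a homotopy between the two maps $B\ZZ/2\to X$ that they define. Hence $\rho(u)$ and $\rho(u')$ define the same class in $[B\ZZ/2,\tY]$, and they are $R$-conjugate by part~(e) of Lemma~\ref{maps}.
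\end{proof}

\begin{theorem}
\label{counterexample}
Let $G$ be a finite perfect group and $n\ge2$. There is an $n$-connected space $X$, with finitely many cells in each dimension, and a map $f\colon X\to Y$ into a connected space, such that
\[
L_fX\simeq Y\qquad\text{and}\qquad\pi_1Y\cong G.
\]
\end{theorem}

\begin{proof}
We may assume that $G$ is nontrivial. Let $f$ be the composite $X\to E\to Y$ from Section~\ref{graphs}. Since $f$ is an $f$-equivalence, it suffices to prove that $Y$ is $f$-local. We show that both of the maps
\begin{equation}
\label{twomaps}
\map(Y,Y)\longrightarrow\map(E,Y)\longrightarrow\map(X,Y)
\end{equation}
are equivalences.

The map $\map(\tY,\tY)\to\map(\tE,\tY)$ is an equivalence, because $\tE\to\tY$ is a mod~$2$ homology equivalence and $\tY$ is $2$-complete. Both $\tE$ and $\tY$ are simply connected, so taking homotopy orbits for the action of $G$ on the target shows that $\map(\tY,Y)\to\map(\tE,Y)$ is an equivalence. Taking homotopy fixed points for the action on the source now shows that the first map in \eqref{twomaps} is an equivalence.

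By \eqref{pushout}, the homotopy fibre of the second map over $\varphi\colon X\to Y$ is the homotopy fibre of
\begin{equation}
\label{restriction}
\map(BR,Y)\longrightarrow\map(BQ,Y)
\end{equation}
over $\varphi|_{BQ}$. We check that it is contractible in each of the two cases of Proposition~\ref{dichotomy}.

Suppose that $\varphi|_{BQ}$ is null. Model $BQ$ by $ER/Q$ with its free action of~$G$. The part of $\map(BR,Y)$ lying over $\map(BQ,Y)_0$ is
\[
\big(\map(BQ,Y)_0\big)^{hG}\simeq\map(BG,Y)\simeq Y,
\]
by Lemma~\ref{sylow} and Proposition~\ref{null}. These equivalences are given by constant maps, as is $Y\simeq\map(BQ,Y)_0$. Hence \eqref{restriction} is an equivalence over the null component.

Suppose now that $\varphi|_{BQ}$ is induced by $\rho\colon Q\to R$ as in Proposition~\ref{dichotomy}. By Lemma~\ref{rigid}, applied to $H=Q$ and to $H=R$, the homotopy fibre in question is that of
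\[
\map(BR,BR)\longrightarrow\map(BQ,BR)
\]
over~$B\rho$. It can be computed with based function complexes, which are equivalent to the discrete sets of homomorphisms. So it is the set of endomorphisms of $R$ that extend~$\rho$. This is a single point by part~(iv) of Proposition~\ref{groups}.
\end{proof}

\begin{corollary}
Let $f\colon X\to Y$ be as in Theorem~{\rm \ref{counterexample}}, with $G$ nontrivial.
\begin{itemize}
\item[{\rm (a)}] The comparison map $\alpha\colon\pi L_fX\to L_{\pi f}(\pi X)$ is not an equivalence, although $X$ is $n$-connected.
\item[{\rm (b)}] The universal cover of the $f$-local space $Y$ is not $f$-local.
\item[{\rm (c)}] If $T$ is $\Omega\Sigma$, $\Omega^\infty\Sigma^\infty$ or $SP^\infty$, then $\gamma\colon L_{Tf}X\to L_fX$ induces the inclusion $1\to G$ on fundamental groups.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) holds because the target of $\alpha$ is trivial. For the other parts, let $g$ be any map such that the universal cover of $L_gX$ is $g$-local. A lift of $X\to L_gX$ to this cover extends over~$L_gX$, and the extension is a homotopy section of the covering. Hence $L_gX$ is simply connected. This proves~(b).

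In (c), we have $\pi_1TY\cong H_1Y=0$, so $Tf$ is a map between simply connected spaces. Based function complexes out of such spaces do not change when the target is replaced by its universal cover. So universal covers of connected $Tf$-local spaces are $Tf$-local, and the argument above applies with $g=Tf$.
\end{proof}

We conclude by showing that Theorem~\ref{counterexample} does not extend to all perfect groups. By the Kan--Thurston theorem~\cite{KT}, there is a group $\Pi$ with a homology equivalence $B\Pi\to S^2$. Such a group is perfect and nontrivial.

\begin{proposition}
\label{infinite}
If $\Pi$ admits a homology equivalence $B\Pi\to S^2$, then $\Pi$ is not the fundamental group of $L_fX$ for any map $f$ and any simply connected space~$X$.
\end{proposition}

\begin{proof}
Suppose that $Z=L_fX$ has fundamental group~$\Pi$, and let $C$ be the homotopy cofibre of $X\to Z$. Then $\pi_1C\cong\Pi$, and $\map_*(C,Z)$ is contractible, since it is the homotopy fibre of the equivalence $\map_*(Z,Z)\to\map_*(X,Z)$.

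The composite $C\to B\Pi\to S^2$ is surjective on $H_2$ by Hopf's theorem. It factors through the plus construction~$C^+$, which is simply connected. By the Hurewicz theorem, $S^2$ is a homotopy retract of~$C^+$. If $\widetilde Z$ denotes the universal cover of~$Z$, then $\map_*(C^+,\widetilde Z)\simeq\map_*(C,\widetilde Z)$. The latter is a nonempty union of components of $\map_*(C,Z)$, so it is contractible. Hence its retract $\Omega^2\widetilde Z$ is contractible, and $Z\simeq B\Pi$. But then the identity of $\Pi$ defines an essential map $C\to Z$, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} J. F. Adams, \emph{On the non-existence of elements of Hopf invariant one}, Ann. of Math. \textbf{72} (1960), 20--104.

\bibitem{Ba} B. Badzioch, \emph{Algebraic theories in homotopy theory}, Ann. of Math. \textbf{155} (2002), 895--913.

\bibitem{BaF} B. Badzioch and M. Feshbach, \emph{A note on localizations of perfect groups}, Proc. Amer. Math. Soc. \textbf{133} (2005), 693--697.

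\bibitem{BW} M. Batanin and D. White, \emph{Left Bousfield localization and Eilenberg--Moore categories}, arXiv:1606.01537.

\bibitem{Bo} A. K. Bousfield, \emph{Localization and periodicity in unstable homotopy theory}, J. Amer. Math. Soc. \textbf{7} (1994), 831--873.

\bibitem{BF} A. K. Bousfield and E. M. Friedlander, \emph{Homotopy theory of $\Gamma$-spaces, spectra, and bisimplicial sets}, in: Lecture Notes in Math. 658, Springer, 1978, 80--130.

\bibitem{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy Limits, Completions and Localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{BLO1} C. Broto, R. Levi and B. Oliver, \emph{Homotopy equivalences of $p$-completed classifying spaces of finite groups}, Invent. Math. \textbf{151} (2003), 611--664.

\bibitem{BLO2} C. Broto, R. Levi and B. Oliver, \emph{The homotopy theory of fusion systems}, J. Amer. Math. Soc. \textbf{16} (2003), 779--856.

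\bibitem{Ca} G. Carlsson, \emph{Equivariant stable homotopy and Sullivan's conjecture}, Invent. Math. \textbf{103} (1991), 497--525.

\bibitem{CGT} C. Casacuberta, M. Golasi\'nski and A. Tonks, \emph{Homotopy localization of groupoids}, Forum Math. \textbf{18} (2006), 967--982.

\bibitem{CRT} C. Casacuberta, O. Ravent\'os and A. Tonks, \emph{Comparing localizations across adjunctions}, Trans. Amer. Math. Soc. \textbf{374} (2021); arXiv:1404.7340. Numbering refers to the arXiv version.

\bibitem{CRTai} C. Casacuberta, J. L. Rodr\'{\i}guez and J.-Y. Tai, \emph{Localizations of abelian Eilenberg--Mac\,Lane spaces of finite type}, Algebr. Geom. Topol. \textbf{16} (2016), 2379--2420.

\bibitem{DF} E. Dror Farjoun, \emph{Cellular Spaces, Null Spaces and Homotopy Localization}, Lecture Notes in Math. 1622, Springer, 1996.

\bibitem{Dw} W. G. Dwyer, \emph{Transfer maps for fibrations}, Math. Proc. Cambridge Philos. Soc. \textbf{120} (1996), 221--235.

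\bibitem{DZ} W. G. Dwyer and A. Zabrodsky, \emph{Maps between classifying spaces}, in: Lecture Notes in Math. 1298, Springer, 1987, 106--119.

\bibitem{FT} W. Feit and J. G. Thompson, \emph{Solvability of groups of odd order}, Pacific J. Math. \textbf{13} (1963), 775--1029.

\bibitem{IK} S. O. Ivanov and G. Kadantsev, \emph{A non-nilpotent localization of a finite $p$-group}, arXiv:2610.16241.

\bibitem{Ja} I. M. James, \emph{Reduced product spaces}, Ann. of Math. \textbf{62} (1955), 170--197.

\bibitem{KT} D. M. Kan and W. P. Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology \textbf{15} (1976), 253--258.

\bibitem{La} J. Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES \textbf{75} (1992), 135--244.

\bibitem{Mi} H. Miller, \emph{The Sullivan conjecture on maps from classifying spaces}, Ann. of Math. \textbf{120} (1984), 39--87.

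\bibitem{Pu} L. Puig, \emph{The hyperfocal subalgebra of a block}, Invent. Math. \textbf{141} (2000), 365--397.

\bibitem{St} J. Strom, \emph{Idempotent functors that preserve cofiber sequences and split suspensions}, arXiv:1205.2140.

\bibitem{Tai} J.-Y. Tai, \emph{On $f$-localization functors and connectivity}, in: Stable and Unstable Homotopy, Fields Inst. Commun. 19, Amer. Math. Soc., 1998.

\bibitem{WY} D. White and D. Yau, \emph{Right Bousfield localization and Eilenberg--Moore categories}, arXiv:1609.03635.

\end{thebibliography}

\end{document}
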